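# The Virasoro Algebra of Critical Restricted SOS Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Koo–Saleur conjecture for the critical restricted SOS chains of type $A$, $D$, $E$. The Fourier modes of the Temperley–Lieb generators converge to the generators of two commuting Virasoro algebras of central charge $1-6/r(r-1)$, where $r$ is the Coxeter number. The states of low energy converge to the state space of a unitary minimal model.

## 1 Introduction

A solvable lattice model at its critical point is expected to have two symmetries. On the lattice there is a quantum group, which makes the transfer matrices commute. At large distances there should be two commuting Virasoro algebras. The first symmetry is an exact algebraic statement. The second is the basic postulate of conformal field theory, and to our knowledge it has been established on the lattice only for models that reduce to free fields. In this paper we derive the second symmetry from the first for the restricted solid-on-solid (RSOS) models.

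### 1.1 Restricted SOS models and minimal models

The RSOS models were introduced by Andrews, Baxter and Forrester [ABF], and Pasquier [Pa1] extended their critical points to all simply laced Dynkin diagrams. Huse [Hu] conjectured that they are described by the unitary minimal models of [BPZ, FQS]. The associated spin chains are also known as anyonic chains; the golden chain [F+] is the case $A_4$.

The lattice side of this picture is well understood. Felder and Ren [FR] showed that Yang–Baxter operators on groupoid-graded vector spaces, and their partial traces, are the natural setting for these models; see also [AF]. They mention the relation to minimal models as a motivation and as a conjecture. Our subject is the operator form of this conjecture, due to Koo and Saleur [KS].

### 1.2 Lattice Virasoro generators

Let $G$ be a Dynkin diagram of type $A$, $D$ or $E$ with Coxeter number $r\ge4$. We also write $G$ for its adjacency matrix. Put
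$$\gamma=\frac\pi r,\qquad \beta=2\cos\gamma,\qquad c=1-\frac6{r(r-1)},$$
and let $(S_a)$ be a positive eigenvector of $G$. Its eigenvalue is $\beta$.

For even $N$, let $\mathcal H_N$ be the Hilbert space whose orthonormal basis consists of the closed paths $(a_j)_{j\in\mathbb Z/N}$ on $G$. The Temperley–Lieb generator $e_j$ changes $a_j$ into $a_j'$ with matrix element $\delta_{a_{j-1},a_{j+1}}(S_{a_j}S_{a_j'})^{1/2}/S_{a_{j-1}}$. The Hamiltonian is $H=\sum_jh_j$, where
$$h_j=\frac{e_\infty-e_j}{v_F},\qquad v_F=r\sin\gamma,\qquad e_\infty=v_F\int_0^\infty I(t)\,dt,\qquad I(t)=\frac{\sinh((r-1)\pi t/2)}{\sinh(r\pi t/2)\cosh(\pi t/2)}.$$
For $n\in\mathbb Z$ define
$$H_n=\frac N{2\pi}\sum_je^{2\pi inj/N}h_j,\qquad P_n=-\frac{iN}{2\pi}\sum_je^{2\pi in(j+1/2)/N}[h_j,h_{j+1}].$$
The Koo–Saleur generators are $L_n^{(N)}=\frac12(H_n+P_n)+\frac c{24}\delta_{n0}$ and $\bar L^{(N)}_{-n}=\frac12(H_n-P_n)+\frac c{24}\delta_{n0}$. We denote by $V(c,h)$ the irreducible Virasoro module of lowest weight $h$.

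**Theorem 1.1.** *There is a unitary representation*
$$\mathcal F=\bigoplus n_{h\bar h}\,V(c,h)\otimes V(c,\bar h)$$
*of two commuting Virasoro algebras, with $n_{00}=1$ and modular invariant character, and there are linear maps $\iota_N\colon\mathcal F\oplus\mathcal F\to\mathcal H_N$, such that the following hold as $N\to\infty$.*

*(i) Suppose $x\in\mathbb R$ is not an eigenvalue of $L_0+\bar L_0-c/12$. For large $N$, $\iota_N$ maps the spectral subspace $L_0+\bar L_0-c/12<x$ isometrically onto the spectral subspace $H_0<x$.*

*(ii) For all $n$ and all vectors $\xi$ of finite energy,*
$$\big\|H_n\iota_N\xi-\iota_N\big(L_n+\bar L_{-n}-\tfrac c{12}\delta_{n0}\big)\xi\big\|\to0 .$$

*(iii) For all $n$ and all vectors $\xi,\xi'$ of finite energy,*
$$\langle\iota_N\xi',L^{(N)}_n\iota_N\xi\rangle\to\langle\xi',L_n\xi\rangle,\qquad\langle\iota_N\xi',\bar L^{(N)}_n\iota_N\xi\rangle\to\langle\xi',\bar L_n\xi\rangle .$$

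The two copies of $\mathcal F$ come from the two colours of the bipartite graph $G$. Let $\psi_0$ be the positive translation invariant ground state of $H$, normalized to length one, and let $\Pi$ be the spectral projection $H_0<x$.

**Corollary 1.2.** *We have $\|H_n\psi_0\|^2\to\frac c{12}(|n|^3-|n|)$ for $n\neq0$. Given $n_1,\dots,n_k$, for every sufficiently large fixed $x$,*
$$\langle\psi_0,L^{(N)}_{n_1}\Pi L^{(N)}_{n_2}\Pi\cdots\Pi L^{(N)}_{n_k}\psi_0\rangle\to\langle0|L_{n_1}\cdots L_{n_k}|0\rangle .$$

By Theorem 1.1, $\mathcal F$ is one of the minimal models classified in [CIZ]. For $r=4,5$ there is only one such model. For $r\ge6$ the expected invariant is $(A_{r-2},G)$, and we do not prove this last identification. We also make no claim about correlation functions of heights.

### 1.3 Earlier work and method

The conjecture of [KS] has been proved for the Ising chain and other free fermions [GRS, ZW, OS]. For interacting unitary chains it is stated as a conjecture in [ZW] and supported by numerical work [KS, MV, GJS]. A different lattice construction of the Virasoro algebra, for the Ising model and the free field, is in [HKV]. The conformal spectrum of the RSOS models was computed in [BR, KP] under assumptions on the zeros of the eigenvalues. We use no such assumptions.

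The main difficulty is to show that left and right movers decouple, that is, that the trace of the stress tensor vanishes in the limit. Our argument starts from an exact formula for the double commutator of $h_j$ with two transfer matrices $T(u)$, $T(v)$. The formula is a form of Pozsgay's construction of current operators [Po]. Its right-hand side is exponentially small in $|u-v|$. For $u\approx\log N$ and $v\approx-\log N$, the two transfer matrices measure the left and the right movers separately, as in [BLZ]. Hence $h_j$ can hardly change both.

Locality then turns this into norm convergence of $H_n$, and the Virasoro relations follow from an exact lattice commutator. We identify the central charge by Cardy's argument [Ca]. The crossing estimates of [DST, DLM] supply the compactness.

### 1.4 Outline of the paper

Section 2 introduces the transfer matrices and proves the double commutator formula. Section 3 describes their eigenvalues. In Section 4 we use the random-cluster model to count the states of low energy. Section 5 shows that the trace of the stress tensor is negligible, and Section 6 proves Theorem 1.1. The ground state energy is computed in Appendix A.

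Throughout, $C$ denotes a positive constant independent of $N$, which may change from line to line.

## 2 Transfer matrices

### 2.1 The Yang–Baxter operator

Let $V$ be the groupoid-graded vector space with one basis vector for each oriented edge of $G$. Then $V^{\otimes n}$ is spanned by the paths of $n$ steps. Put
$$\rho(\theta)=\exp\Big(i\int_0^\infty I(t)\frac{\sin\theta t}t\,dt\Big),\qquad|\operatorname{Im}\theta|<\pi .$$
This is the usual normalizing factor. It satisfies
$$\rho(\theta)\rho(-\theta)=1,\qquad\frac{\rho(i\pi-\theta)}{\rho(\theta)}=\frac{\sinh(\theta/r)}{\sinh((i\pi-\theta)/r)},$$
and it extends to a bounded function on the strip $0\le\operatorname{Im}\theta\le\pi$. The operator
$$\check R(\theta)=\rho(\theta)+\rho(i\pi-\theta)\,e\in\operatorname{End}(V\otimes V)$$
is unitary for real $\theta$. We have $\check R_j(\theta)=\exp(i\theta h_j+O(\theta^3))$ and
$$\check R_1(x)\check R_2(x+y)\check R_1(y)=\check R_2(y)\check R_1(x+y)\check R_2(x).\tag{2.1}$$

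The product $\check R_1(\theta)\cdots\check R_N(\theta)$ on $V^{\otimes(N+1)}$ is a row of $N$ faces. It moves an auxiliary step from the right end to the left end. Fixing the two auxiliary edges gives operators $\mathcal L_{\eta\eta'}(\theta)$ on $V^{\otimes N}$. The transfer matrix on $\mathcal H_N$ is the partial trace $T(\theta)=T_N(\theta)=\sum_\eta\mathcal L_{\eta\eta}(\theta)$.

The following facts are standard. The $T(\theta)$ commute [FR, Section 3]. The operator $U=T(0)$ is the translation with $Uh_jU^{-1}=h_{j-1}$, and
$$\log U^{-1}T(\theta)=i\theta H-\tfrac12\theta^2\sum_j[h_j,h_{j+1}]+O(\theta^3).\tag{2.2}$$
The crossing symmetry of a face, and its symmetry under reflection in a diagonal, give
$$T(\theta)^*=T(i\pi+\bar\theta),\qquad\overline{T(\theta)}=T(-\bar\theta),\qquad\operatorname{tr}T_N(\theta)^M=\operatorname{tr}T_M(\theta)^N.\tag{2.3}$$
So $\mathcal H_N$ has an orthonormal basis $\psi_m$ of joint eigenvectors. We write $\Lambda_m(\theta)$ and $E_m$ for the eigenvalues of $T(\theta)$ and $H$.

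The sign given by the colour of $a_0$ commutes with every $h_j$ and anticommutes with $T(\theta)$. The eigenvalues therefore come in pairs $\pm\Lambda_m$.

For real $\theta$, $\mathcal L_{\eta\eta'}(\theta)$ is a compression of a unitary operator. By crossing, $\mathcal L_{\eta\eta'}(\theta+i\pi)$ is the adjoint of such a compression times a ratio of the numbers $S_a^{1/2}$. The Phragmén–Lindelöf principle gives
$$\|\mathcal L_{\eta\eta'}(\theta)\|\le C,\qquad0\le\operatorname{Im}\theta\le\pi.\tag{2.4}$$

### 2.2 A double commutator

**Proposition 2.1.** *For $u,v\in\mathbb R+i\pi/2$ there are operators $\Omega_j=U^{-j}\Omega_0U^j$ such that*
$$[T(v),[T(u),h_j]]=-i(\Omega_{j+1}-2\Omega_j+\Omega_{j-1}),\qquad\|\Omega_j\|\le Ce^{-2|u-v|/r}.$$

*Proof.* Let $T'_j(u)$ be $T(u)$ with the $j$th face replaced by its derivative. By (2.1), the operator $\check R_j(y)$ exchanges the parameters $u+y$ and $u$ of the faces $j$ and $j+1$. Differentiating at $y=0$ gives Sutherland's relation [Su]
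$$i[h_j,T(u)]=T'_{j+1}(u)-T'_j(u).$$

Let $D(u,v)=\check R_2(v)\check R_1(u)$ be a column of two faces. Then $T(v)T(u)$ is the trace, over vertical paths of two steps, of a product of $N$ such columns. Put $W=\check R(v-u)$, acting on these vertical paths, and $Y=W^{-1}\check R'(v-u)$. Equation (2.1) reads $WD(u,v)=D(v,u)W$. Its derivative in $u$ is
$$W^{-1}\,\partial_uD(v,u)\,W=\partial_uD(u,v)-YD(u,v)+D(u,v)Y .$$
Conjugate each column of $T'_j(u)T(v)$ by $W$ and use the cyclicity of the trace. The result is
$$[T'_j(u),T(v)]=\Omega_j-\Omega_{j-1},$$
where $\Omega_j$ is $T(v)T(u)$ with $Y$ inserted between the columns $j$ and $j+1$. Together with Sutherland's relation this gives the identity.

Now $Y$ is the sum of a scalar and $\varphi(v-u)\,e$, where
$$\beta\varphi(\theta)=\frac1r\Big(\coth\frac{i\pi+\theta}r+\coth\frac{i\pi-\theta}r\Big)=O(e^{-2|\theta|/r}),\qquad\theta\in\mathbb R .$$
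The scalar cancels in $\Omega_j-\Omega_{j-1}$, so we omit it from the definition of $\Omega_j$. Then $\Omega_0$ is $\varphi(v-u)$ times a bounded linear combination of products $\mathcal L_{\zeta\zeta'}(v)\mathcal L_{\eta\eta'}(u)$. The estimate follows from (2.4). ∎

### 2.3 The fusion hierarchy

We recall the functional relations of [BR, KP, ZP]. Their derivation treats one column at a time, so it allows inhomogeneities; these are needed only in Appendix A.

For $0\le t\le\pi/2$, let $\mathsf T_1(x)$ be the transfer matrix whose $k$th face is $\sin(\gamma-u_k)+\sin u_k\,e$, with
$$u_k=\gamma/2+((-1)^kt-ix)/r .$$
Put
$$\mathsf T_0=\phi=\prod_k\sin(u_k-\gamma/2),\qquad\phi_j(x)=\phi\big(x+\tfrac{i\pi(j+1)}2\big)\,\phi\big(x-\tfrac{i\pi(j+1)}2\big),$$
and write $f^\pm(x)=f(x\pm i\pi/2)$. There are commuting Laurent polynomials $\mathsf T_j$ in $e^{x/r}$, of degree at most $N$, with
$$\mathsf T_j^+\mathsf T_j^-=\phi_j+\mathsf T_{j-1}\mathsf T_{j+1}\quad(1\le j\le r-2),\qquad\mathsf T_{r-1}=0.\tag{2.5}$$
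Each $\mathsf T_j$ is a tridiagonal determinant in shifts of $\mathsf T_1$ and $\phi$, divided by shifts of $\phi$. In particular, if an eigenvalue of $\mathsf T_1$ is real on $\mathbb R$, then so is the corresponding eigenvalue of $\mathsf T_j$.

Take $t=0$ and fix a joint eigenvector. Define $Y_j=\mathsf T_{j-1}\mathsf T_{j+1}/\phi_j$ for $1\le j\le r-3$, and $Y_0=Y_{r-2}=0$. These functions are real on $\mathbb R$, and they are holomorphic and bounded in the strip $|\operatorname{Im}x|\le\pi/2$. The function $Y_1$ vanishes to order $N$ at $0$. By (2.5),
$$Y_j^+Y_j^-=(1+Y_{j-1})(1+Y_{j+1}),\qquad\Lambda(\theta)\Lambda(\theta+i\pi)=1+Y_1(\theta).\tag{2.6}$$

**Lemma 2.2.** *For $|\operatorname{Im}x|\le\pi/2$ we have $|Y_j(x)|\le C$ and $|Y_1(x)|\le C|\tanh(x/2)|^N$.*

*Proof.* Let $M_j$ be the supremum of $|Y_j|$ on the strip. On $\mathbb R$ we have $|Y_j^+|=|Y_j^-|$. So (2.6) and the maximum principle give $M_j^2\le(1+M_{j-1})(1+M_{j+1})$. The numbers $m_j=\log(1+M_j)$ then satisfy
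$$m_j\le\log2+\tfrac12(m_{j-1}+m_{j+1}),\qquad m_0=m_{r-2}=0 .$$
Hence $m_j\le j(r-2-j)\log2$. For the second bound, apply the maximum principle to $Y_1/\tanh^N(x/2)$, noting that $|\tanh(x/2)|=1$ on the boundary. ∎

## 3 Eigenvalues

### 3.1 Left and right movers

Fix a joint eigenvector, with eigenvalues $\Lambda(\theta)$ and $E$. Put $\mathcal E=|E|+1/N$.

**Proposition 3.1.** *(i) We have $E\ge-C/N$. For $\pi/4\le\alpha\le3\pi/4$, we have $|\Lambda(i\alpha)|\le\exp(C/N-E/C)$.*

*(ii) There are a sign $\varepsilon$ and real numbers $p,\bar p\ge-C/N$ of size $O(\mathcal E)$ such that*
$$\log\varepsilon\Lambda(\theta)=i(\bar pe^\theta-pe^{-\theta})+O(\mathcal E^2e^{2|\operatorname{Re}\theta|})$$
*whenever $\pi/4\le\operatorname{Im}\theta\le3\pi/4$ and $\mathcal Ee^{|\operatorname{Re}\theta|}\le1/C$. If $\mathcal E\le1/C$, the same estimate holds at $\theta=0$, together with its first two derivatives.*

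*Proof.* Regard $\Lambda$ as a function of $w=e^\theta$ in the upper half-plane. It is a nonzero Laurent polynomial in $w^{1/r}$ times a zero-free factor whose logarithm is $O(1+|\theta|)$. It satisfies $\Lambda(-\bar w)=\overline{\Lambda(w)}$. The Poisson–Jensen formula gives
$$\Lambda(w)=\pm\prod_z\frac{w-z}{w-\bar z}\,\exp\Big(\frac2{\pi i}\int_0^\infty\frac{w\log|\Lambda(t)|}{t^2-w^2}\,dt\Big),\tag{3.1}$$
where $z$ runs over the finitely many zeros. By (2.6) and Lemma 2.2,
$$\big||\Lambda(t)|^2-1\big|\le C\Big|\frac{t-1}{t+1}\Big|^N,\qquad t>0.\tag{3.2}$$
We may therefore differentiate (3.1) at $w=1$. By (2.2) this yields
$$E=\sum_z\frac{2\operatorname{Im}z}{|1-z|^2}-\frac2\pi\int_0^\infty\frac{t^2+1}{(t^2-1)^2}\log|\Lambda(t)|\,dt.\tag{3.3}$$
By (3.2), the positive part of $\log|\Lambda|$ contributes $O(1/N)$ to the integral. Hence $E\ge-C/N$, and the right-hand side of (3.3) remains $O(\mathcal E)$ when all its terms are taken in absolute value.

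Next we locate the zeros. For $0\le\operatorname{Im}\theta\le\pi/4$ the function $\Lambda(\theta+i\pi)$ has no pole, so a zero of $\Lambda$ requires $Y_1(\theta)=-1$. By Lemma 2.2 this is impossible if $|\operatorname{Re}\theta|\le\log N-C$. By symmetry, every zero with $C/N\le|z|\le N/C$ has its argument in $[\pi/4,3\pi/4]$. Together with (3.3), this shows that all zeros satisfy
$$|1-z|\ge(1+|z|)/C,\qquad\min(|z|,|z|^{-1})\le C\mathcal E.\tag{3.4}$$

Let $w=e^{i\alpha}$. By (3.4), each zero lowers $\log|\Lambda(w)|$ by at least $1/C$ times its contribution to (3.3). The same is true of the negative part of $\log|\Lambda(t)|$ for $t\notin[1/2,2]$. All other contributions to either quantity are $O(1/N)$. This proves (i).

For (ii), define
$$\bar p=\sum_{|z|>1}\frac{2\operatorname{Im}z}{|z|^2}-\frac2\pi\int_2^\infty\frac{\log|\Lambda(t)|}{t^2}\,dt,$$
and define $p$ in the same way after replacing $w$ by $-1/w$.

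A zero with $|z|>1$ has $|z|\ge1/(C\mathcal E)\ge2|w|$. Its factor in (3.1) is $z/\bar z$ times
$$\exp\Big(2iw\frac{\operatorname{Im}z}{|z|^2}\big(1+O(\mathcal E|w|)\big)\Big).$$
The product of the phases $z/\bar z$ is $\pm1$, because the zeros are symmetric under $z\mapsto-\bar z$.

In the integral over $t\ge2$, replacing $w/(t^2-w^2)$ by $w/t^2$ makes an error of at most
$$C|w|^2\int_2^\infty t^{-3}\big|\log|\Lambda(t)|\big|\,dt=O(\mathcal E^2|w|^2).$$
To get this bound, use (3.2) for $t\le N/C$ and (3.3) for larger $t$.

The small zeros and the range $t\le1/2$ are treated symmetrically. The range $1/2\le t\le2$ contributes an exponentially small amount, by (3.2). At $w=1$ the same expansions can be differentiated term by term. ∎

By (2.2), the eigenvalues on our eigenvector are
$$U=\varepsilon e^{i(\bar p-p)+O(\mathcal E^2)},\qquad H=p+\bar p+O(\mathcal E^2),\qquad\tfrac{2\pi}NP_0=p-\bar p+O(\mathcal E^2).\tag{3.5}$$

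A sequence of joint eigenvectors, one for each $N$, is said to have *low energy* if $NE$ is bounded.

### 3.2 The ground state

The vector $\psi_0$ is the Perron–Frobenius eigenvector of $T(i\pi/2)$.

**Proposition 3.2.** *We have $\log\Lambda_0(i\pi/2)=\pi c/6N+o(1/N)$.*

The proof is in Appendix A. Since $U\psi_0=\psi_0$, it follows from Proposition 3.1 and (3.5) that $\psi_0$ has low energy, that $\varepsilon=1$, and that $Np/2\pi$ and $N\bar p/2\pi$ both tend to $-c/24$.

## 4 Loops and random clusters

### 4.1 Crossing estimates

For $\theta=i\alpha$ with $0<\alpha<\pi$, both coefficients of $\check R$ are positive. Expanding each face turns a trace of transfer matrices into a sum over loop configurations on a torus [Pa2]. A contractible loop has weight $\beta$. The number $k$ of non-contractible loops is even, and together they have weight $\operatorname{tr}G^k$.

The loops are the cluster boundaries of the critical random-cluster model with $Q=\beta^2\in[2,4)$ on an isoradial graph. By Euler's formula the trace equals
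$$\text{(a product of constants, one for each face)}\times Z\cdot\mathbb E[\chi].\tag{4.1}$$
Here $Z$ and $\mathbb E$ are the partition function and the expectation of the random-cluster model. The factor $\chi$ satisfies $1/C\le\chi\le C$, and $\chi=\operatorname{tr}(G/\beta)^k=2+O(e^{-k/C})$ if $k>0$.

We use the following theorem, proved in [DST] for the square lattice and in [DLM] for doubly periodic isoradial graphs. For $1\le Q\le4$, a rectangle of bounded aspect ratio is crossed by an open path, and by a dual open path, with probability at least $1/C$. This holds under any boundary conditions at a distance comparable to the size of the rectangle.

By the FKG inequality, a cylinder of circumference $N$ and height $\delta N$ is then encircled by a dual circuit with probability at least some $\mathsf p(\delta)>0$, under any boundary conditions. We may take $1-\mathsf p(\delta)\le Ce^{-\delta/C}$. With probability $1-O(e^{-\delta/C})$ the cylinder is encircled by at least $\delta/C$ loops.

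### 4.2 Counting states

**Proposition 4.1.** *Let $M$ be even.*

*(i) If $\pi/4\le\alpha\le3\pi/4$ is fixed and $M/N$ stays in a compact subset of $(0,\infty)$, then $\sum_m|\Lambda_m(i\alpha)|^M$ is bounded.*

*(ii) For $M\ge N$ we have $\operatorname{tr}T(i\pi/2)^M=2\Lambda_0(i\pi/2)^M\big(1+O(e^{-M/CN})\big)$.*

*Proof.* Let $X=(T(i\alpha)T(i\alpha)^*)^{M/2}$. Its trace corresponds to a torus of $M$ rows with alternating angles $\alpha$ and $\pi-\alpha$. Let $Z_M$ be the random-cluster partition function of this torus. Cut the torus into two cylinders $B$ and $B'$ of $M/2$ rows each, and put $\mathsf p=\mathsf p(M/2N)$.

Let $Z(\xi,\xi')$ be the partition function of $B'$ with boundary partitions $\xi$ at the bottom and $\xi'$ at the top. Write $0$ for the free boundary condition. We claim that
$$1\le\frac{Z(\xi,\xi')Z(0,0)}{Z(\xi,0)Z(0,\xi')}\le\mathsf p^{-1}.\tag{4.2}$$

Imposing $\xi$ alone multiplies the weight of a configuration by an increasing function $f$, and imposing $\xi'$ alone multiplies it by an increasing function $f'$. Imposing both multiplies it by at least $ff'$. The FKG inequality gives the lower bound in (4.2).

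On the event $\mathcal D$ that a dual circuit encircles $B'$, the factor is exactly $ff'$. Hence
$$\mathsf pZ(\xi,\xi')\le Z(0,0)\,\mathbb E^0[ff'1_{\mathcal D}],$$
where $\mathbb E^0$ refers to free boundary conditions. Condition on the lowest dual circuit and on everything below it. This determines $f$, and the configuration above is stochastically dominated by the free measure. So $\mathbb E^0[ff'1_{\mathcal D}]\le\mathbb E^0[f]\,\mathbb E^0[f']$, which proves (4.2).

A configuration $\omega$ on $B$ that contains an encircling dual circuit induces separate partitions $\xi^+_\omega$, $\xi^-_\omega$ on the top and bottom of $B$. Let $\mathsf w(\omega)$ be its weight, counting only the clusters that do not meet the boundary. Summing over such configurations, we have
$$\mathsf pZ_M\le\sum_\omega\mathsf w(\omega)Z(\xi^+_\omega,\xi^-_\omega)\le Z_M,$$
$$\mathsf p^2Z_{2M}\le\sum_{\omega,\omega'}\mathsf w(\omega)\mathsf w(\omega')Z(\xi^+_\omega,\xi^-_{\omega'})Z(\xi^+_{\omega'},\xi^-_\omega)\le Z_{2M}.$$
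With (4.2) these give $\mathsf p^4\le Z_{2M}/Z_M^2\le\mathsf p^{-4}$.

By (4.1), the ratio $\operatorname{tr}X^2/(\operatorname{tr}X)^2$ is therefore bounded below. So $\operatorname{tr}X\le C\|X\|$, and (i) follows from Proposition 3.1(i). For $\alpha=\pi/2$ the ratio equals $\frac12+O(e^{-M/CN})$. Since the eigenvalues of $X$ come in equal pairs, this implies (ii). ∎

By Propositions 3.1(ii) and 4.1(i), for each $A$ the number of indices $m$ with $E_m\le A/N$ is bounded uniformly in $N$.

### 4.3 Local operators

**Lemma 4.2.** *For each polynomial $X$ in finitely many $e_j$ there is a number $\varpi(X)$ such that $\langle\psi,X\psi\rangle\to\varpi(X)$ for every sequence $\psi$ of low energy.*

*Proof.* We may assume that $X$ is a monomial. Let $X_j$ be its translates and $X_{\rm av}$ their average. Let $\varrho=T(i\pi/2)^N/\operatorname{tr}T(i\pi/2)^N$.

Inserting $X_j$ in a row multiplies the weight of a loop configuration by a bounded factor $f_j$. This factor is local if the loops that meet the insertion are small. Two distant insertions give the product of their factors if those loops are small.

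By the crossing estimates, the loops through a given point have diameter at most $R$ with probability tending to $1$ as $R\to\infty$. Moreover the random-cluster measures converge locally to the unique infinite-volume measure, and distant boxes are asymptotically independent [DST]. Hence $N^{-1}\sum_jf_j$ converges in probability to a constant $\varpi(X)$, and likewise for $X^*$. The bounded factor $\chi$ in (4.1) does not affect convergence in probability. It follows that
$$\operatorname{tr}\varrho\,(X_{\rm av}-\varpi(X))^*(X_{\rm av}-\varpi(X))\to0 .$$
Finally $\varrho\ge C^{-1}|\psi\rangle\langle\psi|$ by Propositions 3.1 and 4.1, and $\langle\psi,X\psi\rangle=\langle\psi,X_{\rm av}\psi\rangle$. ∎

## 5 The trace of the stress tensor

### 5.1 Conservation laws

Put
$$J_j=[h_j,h_{j+1}],\qquad\tau_j=[h_{j-1},J_j]-2v_F^{-2}h_j .$$
The Temperley–Lieb relations imply $[e_1+e_2,[e_1,e_2]]=2(e_2-e_1)$. It follows that
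$$[H,h_j]=J_{j-1}-J_j,\qquad[H,J_j]=\tau_j-\tau_{j+1}.$$
Thus $-\tau_j$ plays the role of the pressure, and the self-adjoint local operator
$$\Theta_j=-\tau_j-\tfrac14(h_{j-1}+2h_j+h_{j+1})$$
plays the role of the trace of the stress tensor.

In this section we fix a sequence $\psi$ of low energy, with eigenvalues $\Lambda$ and $E$. Constants may depend on the bound for $NE$. Put $\omega_m=E_m-E$, and let $e^{ik_m}$ be the ratio of the eigenvalues of $U$ on $\psi_m$ and $\psi$. Set
$$\sigma_m=|\langle\psi_m,\Theta_0\psi\rangle|^2,\qquad F_m=\frac{|\langle\psi_m,h_0\psi\rangle|}{4\sin^2(k_m/2)}\quad(k_m\ne0).$$
For $k_m\neq0$ the conservation laws give
$$\sigma_m=(\omega_m^2-\sin^2k_m)^2F_m^2.\tag{5.1}$$
Now take matrix elements in Proposition 2.1 and use $\sum_m|\langle\psi_m,\Omega_0\psi\rangle|^2\le\|\Omega_0\|^2$. For $u,v\in\mathbb R+i\pi/2$ we obtain
$$\sum_{k_m\ne0}|\Lambda_m(u)-\Lambda(u)|^2\,|\Lambda_m(v)-\Lambda(v)|^2F_m^2\le Ce^{-4|u-v|/r}.\tag{5.2}$$

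### 5.2 Decoupling

An operator of scaling dimension $2$ would have spectral weight of order $\mu^4$ below the energy $\mu$. The next proposition shows that $\Theta$ has less.

**Proposition 5.1.** *For each $A$, the sum of $F_m^2$ over $k_m\ne0$, $\omega_m\le A/N$ is bounded. For all $\mu\ge1/N$,*
$$\sum_{k_m\ne0,\ \omega_m\le\mu}\sigma_m\le C\mu^{4+2/r}.$$

*Proof.* Since $\Theta_0$ is bounded, we may assume that $\mu$ is small. Choose $A_0\ge\max(4N|E|,1)$. Divide the indices with $k_m\ne0$ into a bottom shell $E_m\le\mu=A_0/N$ and dyadic shells $\mu/2<E_m\le\mu$. It suffices to show, on each shell, that $\sum F_m^2\le C$ and $\sum\sigma_m\le C\mu^{4+2/r}$.

Write $\delta p=p_m-p$ and $\delta\bar p=\bar p_m-\bar p$. For $\mu^{1/2}\le\epsilon\le1/C$ put
$$\Delta_\pm=|\Lambda_m(\theta_\pm)-\Lambda(\theta_\pm)|,\qquad\theta_\pm=i\pi/2\pm\log(\epsilon/\mu).$$
By Proposition 3.1, $\Delta_\pm\ge1$ if $\varepsilon_m\ne\varepsilon$. If $\varepsilon_m=\varepsilon$, then
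$$\Delta_+=\epsilon|\delta\bar p|/\mu+O(\epsilon^2),\qquad\Delta_-=\epsilon|\delta p|/\mu+O(\epsilon^2).\tag{5.3}$$
In the latter case we also have $\max(|\delta p|,|\delta\bar p|)\ge\mu/C$, by (3.5). In a dyadic shell this holds because $\omega_m\ge\mu/4$, and in the bottom shell because $|k_m|\ge2\pi/N$.

First let $\epsilon$ be a small constant. Then $\max(\Delta_+,\Delta_-)\ge1/C$ throughout the shell. Applying (5.2) with $u=v=\theta_+$ and with $u=v=\theta_-$ gives $\sum F_m^2\le C$.

Now let $\epsilon=\mu^{1/r}$. For either value of $\varepsilon_m$, (3.5) and (5.3) give
$$|\omega_m^2-\sin^2k_m|=4|\delta p\,\delta\bar p|+O(\mu^3)\le C\mu^2(\epsilon^{-2}\Delta_+\Delta_-+\epsilon).$$
Insert this in (5.1) and apply (5.2) with $u=\theta_+$, $v=\theta_-$. Since $r\ge4$, we get
$$\sum\sigma_m\le C\mu^4\big(\epsilon^{-4}(\mu/\epsilon)^{8/r}+\epsilon^2\big)\le C\mu^{4+2/r}.\qquad∎$$

### 5.3 Fixed momentum

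Proposition 5.1 bounds a sum over all momenta. Locality allows us to pass to a single momentum. Let $\Theta_x(t)=e^{itH}\Theta_xe^{-itH}$. The Lieb–Robinson bound [LR] states that
$$\|[\Theta_x(t),\Theta_0]\|\le Ce^{C|t|-|x|},$$
where $|x|$ is the distance on the ring.

For an odd function $w(\omega)=\int\tilde w(t)\sin\omega t\,dt$ with $\tilde w$ odd, put
$$g(k)=N\sum_m\sigma_mw(\omega_m)(1_{k_m=k}+1_{k_m=-k}).$$
Then $g(k)=\sum_{x\in\mathbb Z/N}e^{-ikx}\check g(x)$, where
$$\check g(x)=2\sum_m\sigma_mw(\omega_m)\cos k_mx=i\int\tilde w(t)\,\langle\psi,[\Theta_x(t),\Theta_0]\psi\rangle\,dt.\tag{5.4}$$

**Proposition 5.2.** *For $k\ne0$ and $\mu\ge1/N$,*
$$N\sum_{k_m=k,\ \mu\le\omega_m\le2\mu}\sigma_m\le C\min(\mu^{3+2/r},1).$$

*Proof.* If $N\mu$ is bounded, this follows from Proposition 5.1. So assume that $N\mu$ is large.

Choose an odd Schwartz function $w_1$ with $\tilde w_1$ supported in $[-1,1]$, such that $w_1\ge0$ on $[0,\infty)$ and $w_1\ge1$ on $[1,2]$. Take $w(\omega)=w_1(\omega/\mu)$.

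The second expression in (5.4) gives $|\check g(x)|\le Ce^{C/\mu-|x|}$. For $\mu\ge1$ this already shows that $\|g\|_\infty\le C$. For $\mu\le1$, the first expression and Proposition 5.1 give
$$|\check g(x)|\le C\mu^{4+2/r}+|g(0)|/N ,$$
where the last term accounts for the indices with $k_m=0$. We use this bound for $|x|\le C/\mu$ and the exponential bound for larger $|x|$. The result is
$$\|g\|_\infty\le C\mu^{3+2/r}+\frac C{N\mu}\|g\|_\infty .$$
Since $N\mu$ is large, $\|g\|_\infty\le C\mu^{3+2/r}$.

The only negative terms in $g(k)$ have $-C/N\le\omega_m<0$. By Proposition 5.1 their sum is $O(N^{-3-2/r})$. The claim follows. ∎

Put $\hat n=\frac N\pi\sin\frac{\pi n}N$. For $n\neq0$, the matrix element $\langle\psi_m,H_n\psi\rangle$ vanishes unless $k_m=2\pi n/N$, and then its modulus is $2\pi\hat n^2F_m$.

**Corollary 5.3.** *Fix $n\ne0$.*

*(i) The vectors $H_n\psi$ are bounded. For every $\eta>0$, their component on the $\psi_m$ with $\big||N\omega_m/2\pi|-|n|\big|>\eta$ tends to zero in norm.*

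*(ii) For $\mu\le1$,*
$$\sum_{4\pi|n|/N\le\omega_m\le\mu}N\omega_m\,|\langle\psi_m,H_n\psi\rangle|^2\le C\mu^{2/r}.$$

*Proof.* If $k_m=2\pi n/N$ and $\omega_m\ge4\pi|n|/N$, then $F_m^2\le2\sigma_m/\omega_m^4$ by (5.1). Summing Proposition 5.2 over dyadic ranges gives (ii). It also shows that these indices contribute $O(N^{-2/r})$ to $\|H_n\psi\|^2$.

For the remaining indices, Proposition 5.1 gives $\sum F_m^2\le C$ and $\sum N^4(\omega_m^2-\sin^2k_m)^2F_m^2\le CN^{-2/r}$. This proves (i). ∎

## 6 The scaling limit

### 6.1 Commutation relations

Order the $\psi_m$ by energy. By Section 4.2 and Corollary 5.3, every sequence of sizes has a subsequence along which the following holds. For each $m$, either $NE_m\to\infty$, or the sign $\varepsilon_m$ is constant and the limits
$$\ell_m=\lim Np_m/2\pi,\qquad\bar\ell_m=\lim N\bar p_m/2\pi$$
exist. Moreover all matrix elements of the $H_n$ between vectors of the second kind converge.

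Let $\mathcal H$ be the pre-Hilbert space with an orthonormal basis labelled by the indices of the second kind. It carries diagonal operators $\ell$ and $\bar\ell$. They are bounded below, and each spectral subspace $\ell+\bar\ell\le x$ is finite-dimensional. We keep the notation $H_n$, $P_n$ for the limits on $\mathcal H$. By (3.5), $H_0=\ell+\bar\ell$ and $P_0=\ell-\bar\ell$, and $\ell-\bar\ell$ has integer eigenvalues.

Let $n\ne0$. The operator $H_n$ preserves $\varepsilon$ and lowers $\ell-\bar\ell$ by $n$. By Corollary 5.3 it changes $\ell+\bar\ell$ by $\pm n$. Hence
$$H_n=L_n+\bar L_{-n},$$
where $L_n$ shifts $(\ell,\bar\ell)$ by $(-n,0)$ and $\bar L_{-n}$ shifts it by $(0,n)$. We have $L_n^*=L_{-n}$ and $\bar L_n^*=\bar L_{-n}$. By the same corollary, the lattice vectors $H_n\psi_m$ converge in norm.

**Proposition 6.1.** *There are commuting self-adjoint operators $\mathbf c$, $\mathbf d$ on $\mathcal H$, commuting with all $L_n$, $\bar L_n$, $\ell$, $\bar\ell$, with the following property. If we put*
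$$L_0=\ell+\mathbf c/24-\mathbf d,\qquad\bar L_0=\bar\ell+\mathbf c/24-\mathbf d,$$
*then the $L_n$ and the $\bar L_n$ are two commuting Virasoro algebras with central element $\mathbf c$.*

*Proof.* On the lattice, a direct computation gives
$$[H_n,H_m]=\frac N\pi\sin\frac{\pi(n-m)}N\,P_{n+m}.$$
The norm convergence lets us pass to the limit in the matrix elements of the left-hand side. So $[H_n,H_m]=(n-m)P_{n+m}$ on $\mathcal H$. Taking $m=0$ shows that $P_n=L_n-\bar L_{-n}$ for $n\ne0$.

Now let $n,m\ne0$ and $n\ne m$, and separate the components according to their shifts of $(\ell,\bar\ell)$. We find $[L_n,\bar L_{-m}]=0$. If $n+m\ne0$ we also find
$$[L_n,L_m]=(n-m)L_{n+m},\qquad[\bar L_n,\bar L_m]=(n-m)\bar L_{n+m}.$$
Writing $L_n$ as a commutator of two other modes gives $[L_n,\bar L_{-n}]=0$ as well. For $m=-n$ the remaining component reads
$$Z_n:=[L_n,L_{-n}]-2n\ell=[\bar L_n,\bar L_{-n}]-2n\bar\ell .$$
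The first expression commutes with the $\bar L_k$ and the second with the $L_k$, so $Z_n$ is central. The Jacobi identity then forces $Z_n=\mathbf c\,n^3/12-2\mathbf d\,n$ for central operators $\mathbf c$ and $\mathbf d$. ∎

Thus $\mathcal H$ is an orthogonal sum of unitary modules $V(c_i,h_i)\otimes V(c_i,\bar h_i)$. On the $i$th summand, $\mathbf c$ and $\mathbf d$ act by scalars $c_i$ and $d_i$.

### 6.2 The anomaly

Double commutators do not pass to the limit, because states of high energy contribute to them [KS, GJS]. We show that this contribution does not depend on the state.

**Lemma 6.2.** *All diagonal matrix elements of $\mathbf c$ in the basis of $\mathcal H$ are equal.*

*Proof.* Let $\psi$ have low energy and let $n\in\{1,2\}$. Consider
$$A_n=\langle\psi,[H_{-n},[H_0,H_n]]\psi\rangle=\frac N{2\pi}\sum_m\omega_m\big(|\langle\psi_m,H_n\psi\rangle|^2+|\langle\psi_m,H_{-n}\psi\rangle|^2\big).$$
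We evaluate $A_n$ in two ways.

The numbers $b_x=\langle\psi,[h_0,[H,h_x]]\psi\rangle$ are even in $x$, vanish for $|x|>2$, and have sum zero. Hence
$$A_n=\frac{N^4}{8\pi^3}\sum_xb_x\cos\frac{2\pi nx}N=a\,\hat n^2+2\pi b_2\,\hat n^4,$$
where $a$ does not depend on $n$. By Lemma 4.2, $b_2$ tends to a number $b$ that does not depend on $\psi$.

For the second evaluation, fix a small $\mu>0$. Choose a smooth even function $\kappa$ that vanishes near $0$ and equals $1$ outside $[-\mu,\mu]$. Split the sum defining $A_n$ into three parts.

- The terms with $\omega_m<4\pi n/N$ converge to the double commutator in $\mathcal H$. It equals $2n^2(\ell+\bar\ell)+2n\langle Z_n\rangle$.
- The other terms, weighted by $1-\kappa(\omega_m)$, contribute $O(\mu^{2/r})$ by Corollary 5.3(ii).
- The terms weighted by $\kappa(\omega_m)$ contribute $2\pi n^4(1+o(1))\,g(2\pi n/N)$ by (5.1). Here $g$ is the function of Section 5.3 for $w(\omega)=\kappa(\omega)\omega^{-3}$.

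For this $w$, the function $\tilde w$ is bounded and rapidly decreasing. By (5.4) and the Lieb–Robinson bound, $|\check g(x)|\le C(1+|x|)^{-2}$ uniformly in $N$. For fixed $x$ and $t$, the operator $\Theta_x(t)$ is uniformly approximated by polynomials in finitely many $e_j$. So Lemma 4.2 shows that $g(2\pi n/N)$ tends to a number $\Gamma$ that depends on neither $n$ nor $\psi$.

Divide both evaluations by $\hat n^2$ and subtract the case $n=1$ from the case $n=2$. This gives
$$\tfrac12\langle\mathbf c\rangle=\langle Z_2-2Z_1\rangle=6\pi(b-\Gamma)+O(\mu^{2/r}).$$
Compare two basis vectors and let $\mu\to0$. ∎

### 6.3 Modular invariance

For $\operatorname{Re}s,\operatorname{Re}t>0$ put $\mathcal Z(s,t)=\operatorname{tr}_{\mathcal H}e^{-s\ell-t\bar\ell}$. By Proposition 4.1 this is a holomorphic function.

Let $M$ be even with $M/N\to\delta>0$. Let $y=ie^{-i\alpha}$ with $\pi/4\le\alpha\le3\pi/4$. Then
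$$\operatorname{tr}T_N(i\alpha)^M\to\mathcal Z(2\pi\delta y,2\pi\delta/y).$$
Indeed the individual terms converge by Proposition 3.1(ii), and the tail is uniformly small by Propositions 3.1(i) and 4.1(i).

Pass to a further subsequence along which the sizes $M$ also have a limit, with function $\mathcal Z'$. The last identity in (2.3) and analytic continuation in $y$ give
$$\mathcal Z(s,t)=\mathcal Z'(4\pi^2/t,4\pi^2/s)\qquad\text{for }s,t>0\text{ with }st=4\pi^2\delta^2.\tag{6.1}$$
A priori $\mathcal Z'$ depends on $\delta$. However, Propositions 3.2 and 4.1(ii) apply uniformly to all subsequential limits. They give
$$\mathcal Z(s,t)\ge e^{\pi^2c/6s+\pi^2c/6t}\quad(s,t>0),\qquad\mathcal Z(s,s)=2e^{\pi^2c/3s}\big(1+O(e^{-1/Cs})\big)\quad(s\to0).\tag{6.2}$$

We recall two facts about a unitary module $V(c',h)$ [FQS, KR].

- If $c'\ge1$, the logarithm of its character $\operatorname{tr}e^{-s(L_0-c'/24)}$ is asymptotic to $\pi^2/6s$ as $s\to0$.
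- If $c'<1$, then $c'=1-6/k(k+1)$ for an integer $k\ge2$, and $h$ lies in a finite set. The character equals $w\,e^{\pi^2c'/6s}(1+O(e^{-1/Cs}))$ for some $w>0$.

**Proposition 6.3.** *We have $\mathbf c=c$ and $\mathbf d=0$. The number of irreducible summands of $\mathcal H$ is bounded by a constant depending only on $r$.*

*Proof.* The second estimate in (6.2) forces $c_i\le c$ for every summand. Hence only finitely many triples $(c_i,h_i,\bar h_i)$ occur. Grouping the summands by these triples, we can write
$$\mathcal Z(s,t)=\sum_\nu f_\nu(s+t)\,\chi_\nu(s)\bar\chi_\nu(t).$$
This is a finite sum. The $\chi_\nu$, $\bar\chi_\nu$ are characters, and $f_\nu(x)=\sum e^{-xd_i}$ is positive and continuous for $x>0$.

Fix $t$ and let $s\to0$. The terms with the largest central charge dominate. By the first estimate in (6.2), this largest central charge is $c$. Consequently
$$\operatorname{tr}(\mathbf c\,e^{-s\ell-t\bar\ell})/\mathcal Z(s,t)\to c .$$
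By Lemma 6.2 all diagonal matrix elements of $\mathbf c$ are therefore equal to $c$. Since $\mathbf c\le c$, we conclude that $\mathbf c=c$.

The second estimate in (6.2) now becomes
$$\sum_iw_ie^{-2sd_i}=2+O(e^{-1/Cs}),$$
where the $w_i$ belong to a finite set of positive numbers depending only on $r$. Letting $s\to0$ bounds the number of summands. The left-hand side is then an entire function of $s$, and its second derivative at $0$ must vanish. Thus $\sum_iw_id_i^2=0$. ∎

*Proof of Theorem 1.1.* By Proposition 6.3, the subsequential limits fall into finitely many isomorphism classes. Each class is determined by its function $\mathcal Z$, since characters are linearly independent.

Suppose that two classes occur. Then there are infinitely many sizes $N$ such that $N$ and $N+2$ converge to different classes. For a given $\delta$, we may use the same sizes $M$ in (6.1) for both sequences. So the two functions $\mathcal Z$ agree, which is a contradiction.

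Hence there is only one class, and $\mathcal Z'=\mathcal Z$ in (6.1). By (2.3), complex conjugation exchanges $p$ and $\bar p$, so $\mathcal Z(s,t)=\mathcal Z(t,s)$. Together with (6.1) and the integrality of $\ell-\bar\ell$, this is modular invariance.

The colour sign commutes with the $H_n$ and exchanges the subspaces $\varepsilon=\pm1$. Thus $\mathcal H=\mathcal F\oplus\mathcal F$. By Proposition 3.2 the vector $\psi_0$ has $L_0=\bar L_0=0$, and by Proposition 4.1(ii) we have $n_{00}=1$.

Along a convergent subsequence, let $\iota_N$ send the $m$th basis vector of $\mathcal H$ to $\psi_m$. Properties (i)–(iii) were established in Section 6.1. Every sequence of sizes has such a subsequence, and all the limits are isomorphic. A diagonal argument therefore provides maps $\iota_N$ for the whole sequence. ∎

Corollary 1.2 follows, because $\psi_0$ corresponds to the vacuum of the copy $\varepsilon=1$.

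## Appendix A. The ground state energy

The computation in this appendix is the dilogarithm argument of [KP, Za]. We first prove the analytic property on which it rests. In what follows, $\mathsf T_j(x)$ denotes the eigenvalue on the Perron–Frobenius eigenvector of $\mathsf T_1(0)$, and $q_j=\sin((j+1)\gamma)/\sin\gamma$.

**Lemma A.1.** *For $t=0$ and $1\le j\le r-2$, the function $\mathsf T_j$ has no zeros in the strip $|\operatorname{Im}x|\le\pi/2$. The functions $Y_j$, $1\le j\le r-3$, are even and nonnegative on $\mathbb R$, and $Y_j(\pm\infty)=q_{j-1}q_{j+1}$.*

*Proof.* We let $t$ decrease from $\pi/2$ to $0$. For $t<\pi/2$ the matrix $\mathsf T_1(0)$ is nonnegative and irreducible, so its largest eigenvalue is simple.

For $t=\pi/2$ the faces of $\mathsf T_1(0)$ are alternately proportional to $1$ and $e$. Its image lies in the span of the products of $N/2$ adjacent singlets, and on this span it acts as $\sin^N\gamma\cdot G$. So the largest eigenvalue is again simple. The functions $\mathsf T_j$ therefore depend continuously on $t\in[0,\pi/2]$.

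Complex conjugation replaces $x$ by $-\bar x$. Transposition combined with the translation by one site replaces $x$ by $-x$. Hence the $\mathsf T_j$ are real and even on $\mathbb R$.

At $t=\pi/2$, the inversion relation gives $\mathsf T_1(x)=\beta|\sinh((x+i\pi)/r)|^N$ for real $x$. Then (2.5) gives
$$\mathsf T_j(x)=\pm q_j\big|\sinh\big((x+i\pi(j+1)/2)/r\big)\big|^N,\qquad x\in\mathbb R,$$
with signs such that $\mathsf T_{j-1}\mathsf T_{j+1}\ge0$. For $1\le j\le r-2$ these functions have no zeros in the strip.

The limits of $\mathsf T_1/\phi$ at $\pm\infty$ are eigenvalues of operators that do not depend on $t$. By continuity they are constant. So $\mathsf T_j/\phi\to\pm q_j$ for all $t$, and no zero can enter the strip from infinity.

As long as no zero has entered the open strip, the signs on $\mathbb R$ persist. For $t<\pi/2$ and real $x$, (2.5) then gives $|\mathsf T_j^\pm(x)|^2\ge\phi_j(x)>0$. So no zero can reach the boundary of the strip either. ∎

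*Proof of Proposition 3.2.* Put
$$K(x)=\frac1{2\pi\cosh x},\qquad\lambda_j=\log(1+Y_j),\qquad G_N(x)=N\log|\tanh(x/2)|.$$
By Lemma A.1, (2.6) and the Poisson formula for the strip,
$$\log Y_j=\delta_{j1}G_N+K*(\lambda_{j-1}+\lambda_{j+1}),\qquad\log\Lambda_0(i\pi/2)=\int K\lambda_1.\tag{A.1}$$
The $\lambda_j$ are uniformly bounded by Lemma 2.2. Their derivatives are uniformly bounded by (A.1), because $e^{G_N}G_N'$ is.

Let $x_0=\frac12\log N$. Any locally uniform limit of the functions $Y_j(x_0+\cdot)$ has $Y_1=0$ and solves (A.1) for $j\ge2$. There is only one bounded solution of this kind. Indeed $\int K=1/2$, so the suprema $m_j$ of the differences of two solutions $\log Y_j$ satisfy $m_j\le\frac12(m_{j-1}+m_{j+1})$, with $m_1=m_{r-2}=0$. The solution is the constant
$$1+Y_j=\frac{\sin^2(j\pi/(r-1))}{\sin^2(\pi/(r-1))}.$$
By (A.1), the $\lambda_j'$ tend to zero locally uniformly around $x_0$.

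We now evaluate
$$\mathcal I=\sum_{j=1}^{r-3}\int_{x_0}^\infty\big((\log Y_j)'\lambda_j-(\log Y_j)\lambda_j'\big)\,dx$$
in two ways.

First insert (A.1). The convolution terms give a sum, over ordered adjacent pairs $(j,k)$, of the integrals of
$$K(x-y)\big(\lambda_k'(y)\lambda_j(x)-\lambda_k(y)\lambda_j'(x)\big)$$
over $x>x_0$, $y\in\mathbb R$. The region $y>x_0$ cancels by symmetry. The region $y<x_0$ contributes $o(1)$ by dominated convergence. After an integration by parts, the term containing $G_N$ gives
$$\mathcal I=2N\int_{x_0}^\infty\frac{\lambda_1(x)}{\sinh x}\,dx+o(1)=2\pi N\log\Lambda_0(i\pi/2)+o(1).$$

Second, the integrand of $\mathcal I$ is the derivative of $-2\,\mathrm L(1/(1+Y_j))$, where $\mathrm L$ is the Rogers dilogarithm, normalized by $\mathrm L(1)=\pi^2/6$. At infinity, $1+Y_j=q_j^2$. We use the identity [Ki]
$$\sum_{j=2}^{n-2}\mathrm L\Big(\frac{\sin^2(\pi/n)}{\sin^2(j\pi/n)}\Big)=\frac{\pi^2}6\Big(2-\frac6n\Big),$$
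with $n=r-1$ at $x_0$ and with $n=r$ at infinity. It gives
$$\mathcal I\to\frac{\pi^2}3\Big(1-\frac6{r-1}+\frac6r\Big)=\frac{\pi^2c}3 .$$
Comparing the two evaluations proves the proposition. ∎
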